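\documentclass[12pt]{article}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\OPT}{OPT}
\newcommand{\ov}{\mathbin{\triangleright}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{An efficient approximation scheme for 2CNF deletion and binary energy minimization on planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minimization of a pairwise energy is a basic computation in image analysis, statistical physics and inference for Markov random fields. On planar graphs the problem has no constant-factor approximation once there are three labels, and the case of two labels has remained open. For nonnegative costs this case is the planar Min 2CNF Deletion problem, for which the best published ratio is the $O(\sqrt{\log n})$ known for general graphs. In this paper we give a randomized $(1+\varepsilon)$-approximation that runs in time $2^{O(\varepsilon^{-1}\log^2(2/\varepsilon))}$ times a fixed polynomial. It allows arbitrary weights, hard constraints, and deletion of either clauses or variables. The dependence on $\varepsilon$ is nearly optimal under the randomized Exponential Time Hypothesis. The method separates the graph along chains of implications that meet few deleted variables of an optimal solution, and then replaces the unknown values on these chains by an entry of a short list. We also obtain approximation schemes for minimum-weight planar 2-SAT and for the excess of a planar vertex cover over its linear programming bound.
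\end{abstract}

\section{Introduction}
\label{sec:intro}

Pairwise Markov random fields are a standard model for spatial data such as images and spin systems. Finding a most probable configuration on a graph $G$ amounts to minimizing an energy
\begin{equation}
\label{energy}
E(x)=\sum_{v\in V(G)}\theta_v(x_v)+\sum_{uv\in E(G)}\theta_{uv}(x_u,x_v)
\end{equation}
over all assignments $x$ of labels to the vertices. In this paper there are two labels and $G$ is planar. The minimum can be computed exactly when every pairwise term is submodular~\citep{Greig1989}, and also when every term is invariant under swapping the labels~\citep{Hadlock1975}. In general it is NP-hard~\citep{Barahona1982}.

\citet{Li2016} showed that, unless P${}={}$NP, no constant approximation ratio is possible for two labels on general graphs, or for three labels on planar graphs. They left open whether one is possible for two labels on planar graphs. A ratio depends on a convention about additive constants, and we adopt the usual one that every term of~(\ref{energy}) is nonnegative. Section~\ref{subsec:limits} treats the alternative. Each entry $\theta_{uv}(a,b)$ is then the price of violating the clause $(x_u\ne a\vee x_v\ne b)$. The problem is therefore Min 2CNF Deletion, also called Almost 2-SAT: remove a minimum weight of clauses from a 2CNF formula so that it becomes satisfiable. On general graphs this has an $O(\sqrt{\log n})$-approximation~\citep{Agarwal2005}, and a recent preprint shows that every constant ratio is NP-hard already for the special case Min UnCut~\citep{OpenAI2026}. We know of no better published ratio for planar formulas.

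Several methods give approximation schemes for related planar problems. The layering method of~\citet{Baker1994} applies to maximizing the satisfied weight~\citep{Khanna1996,FoxEpstein2015} and to Ising ground states~\citep{Bansal2009}. Its error is a small fraction of the total weight of the constraints, which can be far larger than the violated weight. \citet{Mezei2021} extend layering to minimization under a weak monotonicity condition on the constraints, with a running time that depends on the ratios between costs. Their condition does not cover general implications. For planar metric problems such as $k$-MST one can embed the graph into one of small treewidth~\citep{Le2026}, but our input does not come with a metric. Finally, planar digraphs can be separated by a few directed paths~\citep{Thorup2004}, and this gives polylogarithmic ratios for directed multicut~\citep{Kawarabayashi2021,Chekuri2026}.

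A simple example shows both the difficulty and a way forward. Consider a large grid whose edges are very expensive implications, together with a few cheap clauses that make the formula unsatisfiable. We cannot afford to ignore even one implication, so the grid cannot be cut into independent blocks. However, along an unviolated chain of implications the truth value switches at most once, so the values on the chain can be guessed. Two obstacles remain. We need chains that contain few violations of an unknown optimal solution. We also need to separate the graph recursively, and losing a factor $1+\varepsilon$ at each of about $\log n$ levels would be too much.

In this paper we overcome both by comparing the optimum with a known reference solution. Parts of the formula that are weakly attached to the rest are split off, and each is paid for only once. In what remains, an exchange argument forces the relevant weight to decay exponentially with the distance from the boundary of any region. We describe the method in Section~\ref{sec:method}. Applications and comparisons with existing methods are in Section~\ref{sec:applications}, and Section~\ref{sec:discussion} contains a discussion. The proofs are collected in the Appendix.

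\section{A separator approach}
\label{sec:method}

\subsection{The problem}

Let $\Phi$ be a 2CNF formula on a set $V$ of $n$ variables. We write $\bar\ell$ for the negation of a literal $\ell$ and $\var(\ell)$ for its variable. A unit clause is written $(\ell\vee\ell)$. The formula is \emph{planar} if the graph that joins two variables whenever they share a clause is planar. Each variable has a weight $w(v)\in\mathbb Q_{\ge0}\cup\{\infty\}$. A \emph{deletion set} is a set $D\subseteq V$ such that the clauses containing no variable of $D$ are simultaneously satisfiable. The least weight of a deletion set is $\OPT(\Phi)$.

\begin{theorem}
\label{main}
There is a randomized algorithm which, given a weighted planar 2CNF formula $\Phi$ of encoding length $N$ and $\varepsilon\in(0,1)$, runs in time
$$2^{O(\varepsilon^{-1}\log^2(2/\varepsilon))}N^{O(1)}$$
and returns a deletion set. With probability at least $3/4$ its weight is at most $(1+\varepsilon)\OPT(\Phi)$.
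\end{theorem}

This includes the deletion of weighted clauses. Give the original variables infinite weight, and replace each clause $(\ell\vee\ell')$ by $(\ell\vee z)$ and $(\bar z\vee\ell')$, where $z$ is a new variable carrying the weight of the clause. Planarity is preserved.

For the rest of this section we fix a rational $\delta\in(0,1)$. We assume that $n\ge3$, that the weights are positive integers, and that $W=w(V)$ and $1/\delta$ are bounded by a fixed polynomial in $n$. The proof of Theorem~\ref{main} reduces the general case to this one. We use three parameters,
\begin{equation}
\label{parameters}
J=2\lceil\log_2n\rceil+1,\qquad \eta=\frac{\delta}{16J},\qquad L=2\left\lceil\frac{\log(2/\eta)}{\log(1+\delta/5)}\right\rceil .
\end{equation}

\subsection{Combining solutions}
\label{subsec:combining}

Every formula and subformula below has variable set $V$ and is understood to contain all the tautologies $(v\vee\bar v)$. For $B\subseteq V$, the subformula $\Phi[B]$ keeps the clauses whose variables all lie in $B$.

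A vector $s$ that gives each literal a value in $\{-1,0,1\}$ is \emph{feasible} if $s(\ell)+s(\ell')\ge0$ for every clause $(\ell\vee\ell')$. Its cost is
$$c(s)=\frac12\sum_{v\in V}w(v)\bigl(s(v)+s(\bar v)\bigr).$$
A \emph{solution} is a feasible vector $f$ without zeros. The \emph{status} of a literal $\ell$ under $f$ is true, false or deleted according as $(f(\ell),f(\bar\ell))$ equals $(1,-1)$, $(-1,1)$ or $(1,1)$. The deleted variables form a deletion set $D(f)$ of weight $c(f)$, and every deletion set arises in this way. We call $\ell\to\ell'$ an \emph{arc} if $(\bar\ell\vee\ell')$ is a clause. Then $\bar\ell'\to\bar\ell$ is also an arc, and no arc leads from a true literal to a false one.

Let $s\ov t$ be the vector that equals $s$ where $s$ is nonzero and equals $t$ elsewhere. A \emph{prescription} $T$ fixes the values of some literals to be $1$ or $-1$. For $C\subseteq V$, let $g_C(T)$ be the least cost of a feasible vector that extends $T$ and vanishes outside $C$, and let $g_C(T)=\infty$ if there is none. The next statement is a quantitative form of the persistence property of~\citet{Nemhauser1975} and~\citet{Hammer1984}. It is an instance of bisubmodularity, as used by~\citet{Iwata2016}.

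\begin{proposition}
\label{override}
The value $g_C(T)$ and a minimizer can be computed in polynomial time. If $s$ and $t$ are feasible, then so is $s\ov t$. If moreover both extend $T$ and $s$ vanishes outside $C$, then
$$c(s\ov t)\le c(t)+2\bigl(c(s)-g_C(T)\bigr).$$
\end{proposition}

Let $A\subseteq A'\subseteq V$. A \emph{fence} for $(A,A')$ is a set $F\subseteq A'$ given together with a set $K$ of literals such that
\begin{itemize}
\item $K$ contains both literals of every variable of $A$, and only literals of variables of $A'$;
\item every arc $\ell\to\ell'$ with $\ell\in K$ has $\ell'\in K$ or $\var(\ell')\in F$.
\end{itemize}
A fence in $\Phi$ is also a fence in every subformula. It allows us to splice two solutions.

\begin{proposition}
\label{splice}
Given a fence $F$ for $(A,A')$ and a solution $f$, one can compute a feasible vector $s$, called the mask of $f$, that equals $f$ on $A$, vanishes outside $A'$, and has $c(s)\le w(F)+w(D(f)\cap A')$. For every solution $h$, the vector $s\ov h$ is a solution and
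$$D(s\ov h)\subseteq F\cup\bigl(D(f)\cap A'\bigr)\cup\bigl(D(h)\setminus A\bigr).$$
\end{proposition}

\subsection{Regions and loose sets}
\label{subsec:regions}

Add a new vertex $o$ to the graph of $\Phi$ and extend the result to a simple plane triangulation $H$, which stays fixed. A set $B\subseteq V$ is \emph{solid} if $H-B$ is connected. A \emph{region} is a nonempty solid set $C$ for which $H[C]$ is connected. The set $V$ is solid, and the components of a solid set are regions.

Let $f^\circ$ be any known solution of $\Phi$, called the reference solution, and put $\mu(X)=w(D(f^\circ)\cap X)$. A \emph{loose set} is a solid set $B$ given together with sets $A\subseteq M\subseteq B$, a fence $F$ for $(M,B)$ and a fence $F'$ for $(A,M)$, both in $\Phi$, such that
\begin{equation}
\label{loose}
w(F)+w(F')+\mu(B\setminus A)<\delta\,\mu(M).
\end{equation}
A loose set can be solved separately at a small loss, as we show in Section~\ref{subsec:removing}. Until then we fix a solid set $B$. Our aim is either to solve $\Phi[B]$ approximately or to find a loose set strictly inside $B$.

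Let $C\subseteq B$ be a region. A \emph{boundary condition} $\beta$ gives a status to each variable of $B\setminus C$ that has an $H$-neighbor in $C$. A \emph{completion} of $\beta$ gives statuses to the variables of $C$ so that the inequalities of all clauses of $\Phi[B]$ meeting $C$ hold. Completions exist, since all of $C$ may be deleted. For a completion $f$, the cost $c(f)$ counts only the variables of $C$, and $x_f\in\{0,1\}^C$ denotes the indicator vector of its deleted variables. The least cost of a completion is $\OPT(C,\beta)$.

With the remaining statuses fixed arbitrarily, completions are solutions of the subformula formed by the clauses of $\Phi[B]$ that meet $C$. Thus Propositions~\ref{override} and~\ref{splice} apply to them. In particular, if $s$ is feasible for $\Phi[B]$ and vanishes outside $C$, then $s\ov f$ is a completion of the same $\beta$. From now on $g_C$ refers to $\Phi[B]$.

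\subsection{Choosing a separator}
\label{subsec:separator}

Fix a region $C\subseteq B$, an integer $Z\ge\max(1,\mu(C))$, and a nonnegative integer mass on the vertices of $C$ with positive total. A \emph{walk} is a sequence of literals of variables of $C$ in which consecutive variables are equal or adjacent in $H$. A step of a walk that is not an arc is a \emph{turn}. A \emph{plan} $\pi$ consists of the following.
\begin{itemize}
\item[(P1)] At most three walks with at most $2n$ entries each. Each walk is cut into three consecutive, possibly empty, pieces called its head, body and tail. The set $S$ of variables on the walks is connected in $H$ and has a neighbor outside $C$. Every component of $H[C\setminus S]$ has at most half of the mass.
\item[(P2)] A fence of weight at most $2Z$ for a pair $(A,A')$ with $A'\subseteq C$, where $A$ contains the variables of all bodies.
\item[(P3)] A fence $F$ for another pair $(A,A')$ with $A'\subseteq C$, where $A$ contains the variables of all tails and $w(F)+\mu(A')\le\eta Z$.
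\end{itemize}
For a piece $Q$ and $y\in[0,1]^C$, let $\lambda_Q(y)$ be the number of turns within $Q$ plus the sum of $y(\var(\ell))$ over the entries $\ell$ of $Q$. The \emph{load} of the plan is the affine function
$$\lambda_\pi(y)=\sum_{\text{heads }Q}\lambda_Q(y)+\frac1L\sum_{\text{bodies }Q}\lambda_Q(y).$$
The main structural result is that a single distribution on plans serves all boundary conditions.

\begin{proposition}
\label{plans}
In polynomial time one can find either a loose set $B'\subsetneq B$, or a distribution on polynomially many plans with the following property. For every boundary condition $\beta$ with $\OPT(C,\beta)+\mu(C)\le Z$ and every optimal completion $f$ of $\beta$,
$$\mathbb E\,\lambda_\pi(x_f)\le49.$$
\end{proposition}

\subsection{Listing the values on a separator}
\label{subsec:listing}

If the load is bounded, the status changes $O(1)$ times along each head and $O(L)$ times along each body. Guessing the positions of all these changes would give $n^{O(L)}$ possibilities. That is too many, because $L$ has order $\log\log n$ for fixed $\delta$. We instead locate each change on a body only approximately, by the amount that $g_C$ has grown before the change is reached.

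\begin{proposition}
\label{list}
Given a plan $\pi$, one can compute in time $n^{O(1)}(L/\eta)^{O(L)}$ a list of status assignments to $S$ with the following property. Let $f$ be a completion of any boundary condition $\beta$, with $c(f)\le Z$ and $\lambda_\pi(x_f)\le200$. Then $\beta$ has a completion $f'$ whose restriction to $S$ is on the list and which satisfies $c(f')\le c(f)+2\eta Z$.
\end{proposition}

We always add to the list the assignment that deletes all of $S$.

\subsection{Dynamic programming}
\label{subsec:dp}

We build a random forest. A node holds a region $C$ and a power of two $Z\ge\max(1,\mu(C))$. Since $H[C]$ and $H-C$ are connected, the set $\partial C$ of edges leaving $C$ is a cycle in the dual of $H$. The node also holds a partition of this cycle into intervals, called \emph{sides}. For each side, the outer ends of its edges either all lie outside $B$ or all lie in the separator $S$ of one ancestor. The forest is built as follows.
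\begin{enumerate}
\item For each component $C$ of $H[B]$ and each power of two $Z$ with $\max(1,\mu(C))\le Z\le4W$, create $\lceil\log_2(4|B|/|C|)\rceil$ roots. They have depth $0$ and one side.
\item At a node of even depth, give every vertex of $C$ mass one. At odd depth, orient the cycle $\partial C$ and put one unit of mass on the inner end of the first edge of each side. Apply Proposition~\ref{plans}. If a loose set is found, stop and return it. Otherwise draw a plan with fresh randomness and compute its list.
\item For each component $C'$ of $H[C\setminus S]$ and each power of two $Z'$ with $\max(1,\mu(C'))\le Z'\le2Z$, create $\lceil\log_2(4|C|/|C'|)\rceil$ children. Their sides are $\partial C'\setminus\partial C$ and the intervals into which the sides of the parent cut $\partial C'\cap\partial C$.
\end{enumerate}
For a node $u$ with region $C$ and a boundary condition $\beta$, define
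\begin{equation}
\label{recurrence}
\operatorname{val}(u,\beta)=\min_\alpha\Bigl\{w(D(\alpha))+\sum_{C'}\min_{u'}\operatorname{val}(u',\beta')\Bigr\}.
\end{equation}
Here $\alpha$ ranges over the listed assignments that, together with $\beta$, violate no clause of $\Phi[B]$ that meets $S$ and avoids $C\setminus S$. The set $D(\alpha)$ consists of the variables that $\alpha$ deletes. The node $u'$ ranges over the children with region $C'$, and $\beta'$ is the boundary condition that $\alpha$ and $\beta$ induce for $C'$. Every value is the cost of an actual completion. Taking the best root for each component of $H[B]$, and setting the variables outside $B$ to true, gives a solution of $\Phi[B]$.

\begin{proposition}
\label{dp}
This procedure runs in time $n^{O(1)}(L/\eta)^{O(L)}$. With probability at least $3/4$ it returns either a loose set $B'\subsetneq B$ or a solution of $\Phi[B]$ of cost at most $\OPT(\Phi[B])+\delta\mu(B)$.
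\end{proposition}

\subsection{Removing loose sets}
\label{subsec:removing}

Start with $B=V$ and run the procedure. Whenever it returns a loose set, replace $B$ by that set and run it again. Eventually it returns a solution $h$ of $\Phi[B]$. If $B=V$, output $h$.

Otherwise $B$ is loose, with associated sets $A,M$ and fences $F,F'$. Recursively compute a solution $h'$ of $\Phi[V\setminus M]$, using as reference $f^\circ$ with the variables of $M$ reset to true. Turn $h$ and $h'$ into solutions of $\Phi$ by deleting $V\setminus B$ in the first and $M$ in the second. Output $s\ov h'$, where $s$ is the mask of $h$ for $F$.

\begin{proposition}
\label{improve}
This recursion calls the procedure of Section~\ref{subsec:dp} at most $(n+1)^2$ times. If every call meets the guarantee of Proposition~\ref{dp}, the output is a solution of cost at most $\OPT(\Phi)+3\delta\,c(f^\circ)$.
\end{proposition}

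Theorem~\ref{main} follows by using each output as the next reference solution, for $O(\log n)$ rounds (see Appendix).

\section{Applications}
\label{sec:applications}

\subsection{Binary energies}

Consider~(\ref{energy}) on a planar graph, with two labels, entries in $\mathbb Q\cup\{\infty\}$ and finite minimum $E^*$. Let $E_0$ be the sum of the minima of the individual terms. Subtracting its minimum from each term turns $E-E_0$ into the violated weight of a planar 2CNF formula. Theorem~\ref{main} therefore gives, with probability at least $3/4$, an assignment $\hat x$ with
\begin{equation}
\label{excess}
E(\hat x)-E^*\le\varepsilon\,(E^*-E_0).
\end{equation}
For nonnegative terms $E_0\ge0$, so $E(\hat x)\le(1+\varepsilon)E^*$. This answers the question of~\citet{Li2016} for nonnegative terms, with a ratio arbitrarily close to one.

For finite entries we may first move unary costs between vertices and their incident edges so as to maximize $E_0$. This is a linear program, whose value is the roof dual bound of~\citet{Hammer1984}. Hence~(\ref{excess}) also holds with that bound in place of $E_0$.

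\subsection{Comparison with existing methods}

Three other problems are immediate special cases. Minimum-weight 2-SAT has hard binary clauses and weighted unit clauses. Weighted odd cycle transversal is variable deletion for the clauses $(u\vee v)$ and $(\bar u\vee\bar v)$ on each edge $uv$. For vertex cover, take an optimal dual solution $z$ of the usual linear relaxation. Every vertex cover $X$ satisfies
$$w(X)-\sum_ez_e=\sum_{e\subseteq X}z_e+\sum_{v\in X}\Bigl(w(v)-\sum_{e\ni v}z_e\Bigr).$$
The right side has nonnegative terms on the same graph, so we can approximate the excess of a vertex cover over the linear programming bound. Table~\ref{tab:compare} lists the best published polynomial-time ratios that we know for these problems on planar graphs.

\begin{table}[htb]
\caption{Earlier ratios on weighted planar instances. Theorem~\ref{main} gives $1+\varepsilon$ in every row.\label{tab:compare}}
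\centering
\small
\begin{tabular}{lll}
\hline
Problem & Ratio & Reference\\
\hline
2CNF deletion, binary energies & $O(\sqrt{\log n})$ & \citet{Agarwal2005}\\
Vertex cover above the LP bound & $O(\sqrt{\log n})$ & \citet{Agarwal2005}\\
Minimum-weight 2-SAT & $2$ & \citet{Gusfield1992}\\
Odd cycle transversal & $2.4$ & \citet{Berman2012}\\
\hline
\end{tabular}
\end{table}

\subsection{Comparison with lower bounds}
\label{subsec:limits}

\citet{Marx2007} showed that, under the Exponential Time Hypothesis, planar maximum independent set has no approximation scheme with running time $2^{O(\varepsilon^{-(1-\gamma)})}n^{O(1)}$ for any $\gamma>0$. A planar graph has an independent set with at least $n/4$ vertices, so the complement of a $(1+\varepsilon)$-approximate vertex cover is a $(1-3\varepsilon)$-approximate independent set. Under the randomized form of the hypothesis, the power of $1/\varepsilon$ in the exponent of Theorem~\ref{main} is therefore optimal.

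Some condition on the signs of the terms is also needed. The reduction of~\citet{Lichtenstein1982} produces a planar graph and an integer $k$ such that every vertex cover has at least $k$ vertices, while it is NP-hard to decide whether $k$ suffice. For any $R>0$ the energy
$$1+R\Bigl(\sum_vx_v+\sum_{uv}(1-x_u)(1-x_v)-k\Bigr)$$
has minimum either $1$ or at least $1+R$. Thus, if only the total energy is required to be positive, no constant ratio is possible unless P${}={}$NP. The bound~(\ref{excess}) holds regardless of signs.

\section{Discussion}
\label{sec:discussion}

The scheme loses accuracy in two places. Splitting off a loose set costs a fraction of order $\delta$ of its reference weight, and that weight is never charged for a split again. Passing to a list costs only a fraction of order $\delta/\log n$, so it can be done at every level. This is affordable because exponential decay leaves only $O(\log\log n)$ layers of a region relevant, for fixed $\delta$.

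Several ingredients are adapted from earlier work. Separators made of paths from a root go back to~\citet{Lipton1979}. Counting changes of direction is due to~\citet{Thorup2004}, and~\citet{Kawarabayashi2021} combined it with lengths from a linear program. Our fences come from region growing in the manner of~\citet{Garg1996}. Obtaining a distribution from the ellipsoid method follows~\citet{Carr2002}, and the independent repetition of subproblems resembles~\citet{Karger1996}. The new steps are the exchange inequalities that yield one distribution for all boundary conditions, and the short lists of Proposition~\ref{list}.

The result is theoretical. The degree of the polynomial is an absolute constant but a large one, and we have not implemented the algorithm. We do not know whether it can be derandomized. Planarity is used only to find the three walks and to bound the number of sides, and it would be interesting to extend these two steps to graphs that exclude a fixed minor.

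\section*{Appendix}

\begin{proof}[Proof of Proposition~\ref{override}]
A vector is feasible exactly when a value $-1$ on one literal of a clause forces the value $1$ on the other. To compute $g_C(T)$, solve the linear program in which the values range over $[-1,1]$. Given an optimum $s$ and $\theta\in(0,1)$, replace each entry by its sign if its absolute value exceeds $\theta$, and by $0$ otherwise. The result is feasible and keeps the fixed entries. For uniform $\theta$ its mean is $s$, so the best threshold gives a minimizer.

If $s$ vanishes on both literals of a clause, then $s\ov t$ agrees there with $t$. Otherwise $s$ equals $1$ on one of them. Hence $s\ov t$ is feasible.

Let $p$ equal $s$ where $t=s$, and let $q$ equal $s$ where $t\ne-s$. Both are zero elsewhere. Consider a clause $(\ell\vee\ell')$. If $p(\ell)=-1$, then $s(\ell')=t(\ell')=1$, so $p(\ell')=1$. If $q(\ell)=-1$, then $s(\ell)=-1$ and $t(\ell)\le0$. In that case $s(\ell')=1$ and $t(\ell')\ge0$, so $q(\ell')=1$. Thus $p$ and $q$ are feasible. Both extend $T$ and vanish outside $C$, so both cost at least $g_C(T)$. Checking the cases $s=0$, $t=s$, $t=0$ and $t=-s$ in each coordinate gives
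$$(s\ov t)-t=(s-p)+(s-q).$$
The inequality follows because $c$ is linear.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{splice}]
Define
$$s(\ell)=\begin{cases}
-1&\text{if }f(\ell)=-1\text{ and }\bar\ell\in K,\\
1&\text{if }f(\ell)=1\text{, and }\ell\in K\text{ or }\var(\ell)\in F,\\
0&\text{otherwise.}
\end{cases}$$
Suppose that $s(\ell)=-1$ and $(\ell\vee\ell')$ is a clause. Then $f(\ell')=1$, and the arc $\bar\ell\to\ell'$ starts in $K$. So $s(\ell')=1$, and $s$ is feasible. Clearly $s=f$ on $A$ and $s=0$ outside $A'$.

Let $v\notin F\cup D(f)$, and let $\ell$ be its true literal. Then $(s(\ell),s(\bar\ell))$ is $(1,-1)$ if $\ell\in K$ and $(0,0)$ otherwise. So $v$ contributes nothing to $c(s)$. It can be deleted in $s\ov h$ only in the second case, and then $v\in D(h)\setminus A$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{plans}]
Call $f$ \emph{admissible} if it is an optimal completion of some boundary condition and $c(f)+\mu(C)\le Z$.

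\medskip\noindent\emph{Step 1: valid inequalities.}
For admissible $f$, the vector $y=x_f$ satisfies
\begin{equation}
\label{budget}
y\in[0,1]^C,\qquad\sum_{v\in C}w(v)y(v)\le Z-\mu(C).
\end{equation}
For every fence $F$ for a pair $(A,A')$ with $A'\subseteq C$, it also satisfies
\begin{equation}
\label{exchange}
\sum_{v\in A}w(v)y(v)\le w(F)+\mu(A').
\end{equation}
Otherwise, by Proposition~\ref{splice}, the mask $s$ of $f^\circ$ would make $s\ov f$ a cheaper completion of the same boundary condition.

Steps 2 to 4 give a polynomial-time oracle. For any rational $y$ it returns a violated inequality of type~(\ref{budget}) or~(\ref{exchange}), or a loose set strictly inside $B$, or a plan with $\lambda_\pi(y)\le48$. We may assume that~(\ref{budget}) holds.

\medskip\noindent\emph{Step 2: layers and fences.}
Give a step along an arc $\ell\to\ell'$ the length $y(\var(\ell))$, and give every turn length $1$. Let $\phi(\ell)$ be the least length of a walk that ends at $\ell$ and starts at a literal whose variable has an $H$-neighbor outside $C$. Put $d(v)=\min(\phi(v),\phi(\bar v))$. Every step has length at most $1$, so
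\begin{equation}
\label{twins}
d(\var(\ell))\le\phi(\ell)\le d(\var(\ell))+1 .
\end{equation}
For $v\in C$, let $P_v$ be such a walk of length $d(v)$ that ends at a literal of $v$ and repeats no literal. The value of $\phi$ at each entry of $P_v$ is the length of the walk up to that entry. For $i\ge0$ define
$$V_i=\{v\in C:d(v)>3i\},\qquad a_i=\sum_{v\in V_i}w(v)y(v),\qquad b_i=\mu(V_i).$$
No vertex of $V_0$ has a neighbor outside $C$, so $V_i\subsetneq C$. Also $V_i$ is solid, because for $v\in C\setminus V_i$ the walk $P_v$ avoids $V_i$.

For $\theta\in[3i+2,3i+3]$, let $K$ consist of the literals $\ell$ of variables of $C$ with $\phi(\bar\ell)>\theta$. Let $F$ consist of the variables $v\in C$ that have a literal $\ell$ with $\phi(\ell)\le\theta<\phi(\ell)+y(v)$. By~(\ref{twins}), $K$ contains all literals of $V_{i+1}$ and only literals of $V_i$, and $F\subseteq V_i\setminus V_{i+1}$.

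Let $\ell\to\ell'$ be an arc of $\Phi$ with $\ell\in K$ and $\ell'\notin K$. Since $\var(\ell)\in V_0$, we have $\var(\ell')\in C$. The arc $\bar\ell'\to\bar\ell$ gives
$$\phi(\bar\ell')\le\theta<\phi(\bar\ell)\le\phi(\bar\ell')+y(\var(\ell')),$$
so $\var(\ell')\in F$. Thus $F$ is a fence for $(V_{i+1},V_i)$ in $\Phi$. For uniform $\theta$, a variable $v$ lies in $F$ with probability at most $2y(v)$. There are $O(n)$ different choices of $F$, and the lightest one, $F_i$, satisfies
\begin{equation}
\label{fenceweight}
w(F_i)\le2(a_i-a_{i+1}).
\end{equation}

\medskip\noindent\emph{Step 3: exponential decay.}
For $0\le i\le L$, test~(\ref{exchange}) for $F_i$. Test also~(\ref{loose}) for the sets $V_{i+2}\subseteq V_{i+1}\subseteq V_i$ with the fences $F_i$ and $F_{i+1}$. If we find a violated inequality or a loose set, we return it.

Otherwise put $m_i=2a_i+b_i$, and for $i\le L-2$ put $\Delta=m_i-m_{i+2}$. By~(\ref{fenceweight}) and the failure of~(\ref{loose}),
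$$\Delta\ge w(F_i)+w(F_{i+1})+\mu(V_i\setminus V_{i+2})\ge\delta\,b_{i+1}.$$
By~(\ref{exchange}), $a_{i+2}\le w(F_{i+1})+b_{i+1}\le\Delta+\Delta/\delta$. Therefore $m_{i+2}\le2\Delta+3\Delta/\delta\le5\Delta/\delta$, which says that $m_i\ge(1+\delta/5)m_{i+2}$. Since $m_0\le2Z$, the choice of $L$ in~(\ref{parameters}) gives $m_L\le\eta Z$. Hence
\begin{equation}
\label{twofences}
w(F_0)\le2Z,\qquad w(F_L)+\mu(V_L)\le\eta Z .
\end{equation}

\medskip\noindent\emph{Step 4: three walks.}
The walks $P_v$ need not form a tree in $H$, so we use a parity argument. For every vertex $v$ of $H$ choose a graph walk $R_v$ from $o$ to $v$. If $v\notin C$ it stays in $H-C$. If $v\in C$ it first stays in $H-C$ and then follows the variables of $P_v$. For an edge or face $\sigma$, let $X_\sigma$ be the set of vertices on the walks $R_v$ with $v\in\sigma$. Vertices outside $C$ have mass zero.

Suppose that for every face $\sigma$ the graph $H-X_\sigma$ has a \emph{heavy} component, meaning one with more than half of the mass. Then $H-X_e$ has a unique heavy component for every edge $e$, and it contains the heavy component of $H-X_\sigma$ whenever $e\subseteq\sigma$. For $e=uv$, the edges of $R_u$, $e$ and $R_v$ sum modulo $2$ to an even subgraph. This subgraph is the boundary of exactly two sets of faces, which are complementary. None of its edges touches the heavy component of $H-X_e$, so all faces touching that component belong to the same one of the two sets. Let $I_e$ be the other set.

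For a face $\sigma$, the sum modulo $2$ of $I_e$ over its three edges has the same boundary as $\sigma$. It is therefore $\{\sigma\}$ or the complement of $\{\sigma\}$. It omits the faces touching the heavy component of $H-X_\sigma$, and $\sigma$ is not one of those faces. So it equals $\{\sigma\}$. Now sum over all $\sigma$. Each $I_e$ occurs twice, so the total is empty, and yet the total is the set of all faces. This is a contradiction.

So some face $\sigma$ has no heavy component, and we find it by trying all faces. Take the walks $P_v$ with $v\in\sigma\cap C$. Their variables form the set $S=X_\sigma\cap C$. It is nonempty, because $C$ is connected and carries all the mass. It is connected, because the ends of the walks are pairwise adjacent. Thus (P1) holds.

Let the head, body and tail of each walk consist of the entries with $\phi\le4$, with $4<\phi\le3L+4$ and with $\phi>3L+4$, respectively. By~(\ref{twins}) the bodies lie in $V_1$ and the tails lie in $V_{L+1}$. By~(\ref{twofences}), the fences $F_0$ and $F_L$ provide (P2) and (P3).

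Consider a piece $Q$ of length at most $R$ with $t$ turns, so that $t\le R$. The length counts all turns, and it counts the $y$-values of all entries except the last one and those followed by a turn. Hence $\lambda_Q(y)\le R+t+1\le2R+1$. This is at most $9$ for a head and at most $7L$ for a body. Therefore $\lambda_\pi(y)\le48$.

\medskip\noindent\emph{Step 5: the distribution.}
Consider the system consisting of~(\ref{budget}), all inequalities~(\ref{exchange}), and $\lambda_\pi(y)\ge49$ for all plans $\pi$. Each inequality has polynomial encoding length. Given a separation oracle for such a system, the ellipsoid method finds a point or proves that none exists in polynomial time~\citep[Theorem~6.4.1]{Grotschel1988}. Run it with our oracle, and stop if a loose set appears. Otherwise every query is answered by a violated inequality, so the method reports that there is no point. The same run is valid for the subsystem of inequalities that were returned, so this subsystem has no solution either.

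Let $\mathcal Q$ be the polytope defined by~(\ref{budget}) and the returned inequalities of type~(\ref{exchange}). It contains $0$, and it contains $x_f$ for every admissible $f$. At each $y\in\mathcal Q$ some returned plan has load less than $49$. The loads are affine, so by the minimax theorem some distribution on the returned plans has expected load at most $49$ throughout $\mathcal Q$. A linear program of polynomial size finds it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{list}]
Fix $f$ as in the statement. A \emph{run} is a maximal interval of entries with the same status under $f$. Suppose a piece $Q$ has $t$ turns and $t'$ deleted entries. Cutting at the turns and removing the deleted entries leaves at most $t+t'+1$ chains of arcs. On each chain the false entries precede the true ones. So $Q$ has at most $2(t+t'+1)+t'\le3\lambda_Q(x_f)+2$ runs. Each head therefore has at most $602$ runs, and the concatenation $\ell_1,\ldots,\ell_p$ of the bodies has at most $k=1806L$ runs.

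Write $g=g_C$, and let $T^*$ be the restriction of $f$ to the variables of the bodies. The mask of $f$ for the fence in (P2) shows that $g(T^*)\le3Z$. Hence $g(T)\le3Z$ for every $T\subseteq T^*$. Put $\tau=\eta Z/(2k)$.

\medskip\noindent\emph{The decoder.}
The decoder does not know $f$ or $\beta$. It keeps a prescription $T$, initially empty, and a position $i$, initially $1$. It reads at most $k$ instructions $(\sigma,r)$, where $\sigma$ is a status and $r$ is an integer with $0\le r\le6k/\eta$.

For $j\ge i-1$, let $T[j]$ be $T$ together with the requirement that $\ell_i,\ldots,\ell_j$ have status $\sigma$. Set $g(T[j])=\infty$ if this is contradictory. Let $j^*$ be the least $j\in\{i,\ldots,p\}$ with $g(T[j])>g(T)+\tau$, and let $j^*=p+1$ if there is none. The index $j^*$ is recomputed before each of the following moves.
\begin{itemize}
\item To \emph{commit}, replace $T$ by $T[j^*]$ and $i$ by $j^*+1$.
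\item To \emph{close}, record a minimizer for $g(T[j^*-1])$, leave $T$ unchanged, and replace $i$ by $j^*$.
\end{itemize}
The instruction $(\sigma,r)$ tells the decoder to commit $r$ times and then close once. Minimizers are chosen by a fixed rule. We discard a sequence of instructions if it commits with $j^*=p+1$ or with $g(T[j^*])=\infty$, or if it ends with $i\le p$.

Every other sequence yields feasible vectors $s_1,\ldots,s_q$ with $q\le k$, all vanishing outside $C$. Let $T_1\subseteq\cdots\subseteq T_q$ be the values of $T$ when they were recorded. Then $s_h$ extends $T_h$ and $c(s_h)\le g(T_h)+\tau$. Every entry of a body is passed during a commit or a close, so some $s_h$ is nonzero on both literals of its variable.

Let $s_0$ be the mask of $f^\circ$ for the fence in (P3). It is nonzero on both literals of every variable of a tail. Consequently the restriction to $S$ of
$$f'=s_0\ov\bigl(s_1\ov(\cdots\ov(s_q\ov f)\cdots)\bigr)$$
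is determined by the instructions and by the statuses of $f$ on the heads. There are $(L/\eta)^{O(L)}$ sequences of instructions, and $n^{O(1)}$ status patterns with at most $602$ runs on each head. The list consists of all assignments obtained from consistent choices of these data.

\medskip\noindent\emph{Good instructions.}
We choose the instructions so that always $T\subseteq T^*$. Suppose an instruction starts at $i\le p$. Let $\sigma$ be the status of $\ell_i$ under $f$, and let $e$ be the last position of its run. Commit as long as $j^*\le e$, and then close. These commits agree with $f$. Each raises $g(T)$ by more than $\tau$, so their number is at most $3Z/\tau=6k/\eta$. After closing we have $i>e$, so $k$ instructions suffice.

Put $f_{q+1}=f$ and $f_h=s_h\ov f_{h+1}$ for $h=q,\ldots,1$. Then $f_{h+1}$ extends $T_h$. For $h=q$ this holds because $T_q\subseteq T^*$, and for $h<q$ it holds because $s_{h+1}$ extends $T_{h+1}\supseteq T_h$. Proposition~\ref{override} gives $c(f_h)\le c(f_{h+1})+2\tau$, so $c(f_1)\le c(f)+\eta Z$. By Proposition~\ref{splice} and (P3), $f'=s_0\ov f_1$ costs at most $c(f_1)+\eta Z$. All of $s_0,\ldots,s_q$ vanish outside $C$, so $f'$ is a completion of $\beta$.
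\end{proof}

\begin{proof}[Proof of Proposition~\ref{dp}]
\emph{Regions and sides.}
By (P1), $C\setminus S$ is solid, so each of its components $C'$ is a region. The set $C\setminus C'$ is connected, since $S$ is connected and every other component of $H[C\setminus S]$ is adjacent to $S$. The edges of $\partial C\cup\partial C'$ thus separate $H$ into exactly three connected parts. By Euler's formula they form a subgraph of the dual with cycle rank two. If the cycles $\partial C$ and $\partial C'$ share an edge, this subgraph therefore consists of three internally disjoint paths with the same ends.

It follows that $\partial C\cap\partial C'$ is empty or a single path of both cycles. The rest of $\partial C'$ is one interval, whose edges end in $S$. So the sides are well defined. The child has at most $q'+2$ sides, where $q'$ counts the sides of the parent whose first edge has its inner end in $C'$. If the parent has $q$ sides, then $q'\le q$, and $q'\le q/2$ when the parent has odd depth. By induction there are at most $6$ sides at even depth and at most $8$ at odd depth.

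\medskip\noindent\emph{Running time.}
The size of a region is at least halved every two levels, so all depths are less than $J$. Along a path from a root, the exponents $j_t=\log_2Z$ satisfy $0\le j_0\le\log_2(4W)$ and $0\le j_{t+1}\le j_t+1$. So $t-j_t$ is a nondecreasing sequence of $O(\log n)$ integers in an interval of length $O(\log n)$. There are $n^{O(1)}$ such sequences.

Fix one sequence of exponents. Over the children of a node that follow it, the sum of $|C'|^2$ is at most
$$\sum_{C'}\frac{4|C|}{|C'|}\,|C'|^2\le4|C|^2.$$
Hence at most $4^{t+1}n^2$ nodes of depth $t$ follow the sequence, and the forest has polynomial size. A boundary condition that arises at a node in~(\ref{recurrence}) is determined by list entries of at most eight ancestors. Storing the computed values and using Proposition~\ref{list} gives the stated time.

\medskip\noindent\emph{Accuracy.}
For the analysis, suppose that finding a loose set at a node stops only the subtree of that node. For an integer $U\ge0$, let $Z(U)$ be the least power of two that is at least $\max(1,U)$. Fix a node $u$ of depth $t$ with data $(C,Z)$, and fix a boundary condition $\beta$ before the plan of $u$ is drawn. Put $U=\OPT(C,\beta)+\mu(C)$ and assume $Z=Z(U)$. Say that $u$ \emph{succeeds} if its subtree finds a loose set or
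$$\operatorname{val}(u,\beta)+\mu(C)\le(1+4\eta)^{J-t}\,U.$$
We show by induction on $|C|$ that $u$ succeeds with probability at least $1/2$.

We may assume that $u$ itself finds no loose set. Fix an optimal completion $f$ of $\beta$. By Proposition~\ref{plans} and Markov's inequality, the plan has $\lambda_\pi(x_f)\le200$ with probability more than $3/4$. Condition on such a plan, and take $f'$ from Proposition~\ref{list}. We have
\begin{equation}
\label{onelevel}
c(f')+\mu(C)\le(1+4\eta)U .
\end{equation}
For $U\ge1$ this holds because $Z\le2U$. For $U=0$ it holds because costs are integers and $2\eta Z<1$.

Let $\alpha$ be the restriction of $f'$ to $S$. For each component $C'$, let $\beta'$ be the induced boundary condition and put $U'=\OPT(C',\beta')+\mu(C')$. By~(\ref{onelevel}),
$$w(D(\alpha))+\mu(S)+\sum_{C'}U'\le(1+4\eta)U .$$
In particular $U'\le2Z$, so $u$ has children with data $(C',Z(U'))$. They are independent, and by induction they all fail for $\beta'$ with probability at most $|C'|/(4|C|)$. So with conditional probability at least $3/4$, every component has a successful child. In that event $u$ succeeds, by~(\ref{recurrence}) and the last display. The total failure probability is at most $1/2$, which completes the induction.

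The same union bound applies to the roots, where the boundary condition is empty and $Z(U)\le4W$. So with probability at least $3/4$ either a loose set is found or the output $h$ satisfies
$$c(h)+\mu(B)\le(1+4\eta)^J\bigl(\OPT(\Phi[B])+\mu(B)\bigr).$$
Finally $(1+4\eta)^J\le e^{\delta/4}\le1+\delta/2$ and $\OPT(\Phi[B])\le\mu(B)$. Hence $c(h)\le\OPT(\Phi[B])+\delta\mu(B)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{improve}]
The set $B$ shrinks after each call that returns a loose set, so each level of the recursion makes at most $n+1$ calls. By~(\ref{loose}) we have $\mu(M)>0$, so each level removes a variable from $D(f^\circ)$. There are thus at most $n+1$ levels. We use induction on their number. If the level ends with $B=V$, Proposition~\ref{dp} gives the bound.

Otherwise let $f^*$ be an optimal solution of $\Phi$, and put $D^*=D(f^*)$. Splice $f^*$ into $f^\circ$ with the fence $F'$, and restrict the result to $B$. Proposition~\ref{splice} gives
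$$\OPT(\Phi[B])\le w(F')+w(D^*\cap M)+\mu(B\setminus A).$$
Also $\OPT(\Phi[V\setminus M])\le w(D^*\setminus M)$, and $\mu(B)\le\mu(M)+\mu(B\setminus A)\le2\mu(M)$ by~(\ref{loose}). By Propositions~\ref{splice} and~\ref{dp} and the induction hypothesis, the output costs at most
\begin{align*}
&w(F)+\OPT(\Phi[B])+\delta\mu(B)+\OPT(\Phi[V\setminus M])+3\delta\mu(V\setminus M)\\
&\quad\le w(D^*)+\bigl[w(F)+w(F')+\mu(B\setminus A)\bigr]+2\delta\mu(M)+3\delta\mu(V\setminus M).
\end{align*}
The bracket is less than $\delta\mu(M)$, so the total is at most $\OPT(\Phi)+3\delta\mu(V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
It suffices to obtain the ratio $(1+\varepsilon)^2$ when $1/\varepsilon\ge2$ is an integer. If $n<3$ or $n<1/\varepsilon$, try all subsets of $V$. So assume otherwise.

Using 2-SAT, find the least $a\ge0$ for which $\{v:w(v)\le a\}$ is a deletion set. The cases $a=0$ and $a=\infty$ are trivial. In the other cases $a\le\OPT(\Phi)\le na$. Put $\rho=\varepsilon a/n$ and
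$$w'(v)=1+\lfloor\min(w(v),4na)/\rho\rfloor .$$
These are positive integers with sum at most $5n^4$, and $\min(w(v),4na)\le\rho w'(v)\le w(v)+\rho$. A $(1+\varepsilon)$-approximate deletion set $D$ for $w'$ therefore satisfies
$$\sum_{v\in D}\min(w(v),4na)\le(1+\varepsilon)^2\OPT(\Phi)<4na .$$
So $D$ contains no variable of weight at least $4na$, and $w(D)\le(1+\varepsilon)^2\OPT(\Phi)$. From now on we use the weights $w'$, for which the optimum is at least $1$.

Take $\delta=\varepsilon/12$, and start with the solution that deletes every variable. Apply Proposition~\ref{improve} repeatedly, each time with the preceding output as the reference solution. If all calls meet their guarantee, the successive costs satisfy $c_0=W$ and $c_{i+1}\le\OPT(\Phi)+\varepsilon c_i/4$. After $r=\lceil\log_4(2W/\varepsilon)\rceil$ rounds,
$$c_r\le\frac{\OPT(\Phi)}{1-\varepsilon/4}+\frac\varepsilon2\le(1+\varepsilon)\OPT(\Phi).$$
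The procedure of Section~\ref{subsec:dp} is called $O(n^2\log n)$ times. Replace each call by $O(\log n)$ independent runs, keeping a loose set if any run finds one and the cheapest solution otherwise. Then all calls meet their guarantee with probability at least $3/4$.

By~(\ref{parameters}), $1/\eta=O(\varepsilon^{-1}\log n)$ and $L=O(\varepsilon^{-1}\log(1/\eta))$. Hence
$$(L/\eta)^{O(L)}=\exp\Bigl(O\bigl(\varepsilon^{-1}\log^2(\varepsilon^{-1}\log n)\bigr)\Bigr).$$
If $\log n\le\varepsilon^{-2}$, the exponent is $O(\varepsilon^{-1}\log^2(2/\varepsilon))$. Otherwise it is $O(\sqrt{\log n}\,(\log\log n)^2)=O(\log n)$. This gives the stated running time.
\end{proof}

\end{document}
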